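\documentclass[10pt]{revtex4}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\langle #1\rangle_{\beta,\Lambda}}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\prf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\square$\par\medskip}

\begin{document}

\title{Long range order for lattice dipoles in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that continuous classical spins on the square lattice, coupled only by the untruncated dipolar force, have orientational long range order at low temperature. This holds both for the dipoles of the two-dimensional Coulomb potential and for a film of physical dipoles. For the film we show that every ergodic Gibbs state is striped along a lattice axis, and that its order parameter is $1-(\kappa+o(1))\beta^{-1}\log\beta$, with an explicit constant $\kappa$. The proof combines reflection positivity, an analysis of the spin wave free energy, and Ward identities.
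\end{abstract}

\maketitle

\section{Introduction}

A square array of freely rotating dipoles is among the simplest models of a magnetic film. Its Hamiltonian has no continuous symmetry, so the Mermin--Wagner theorem does not apply. Nevertheless its ground states form a circle, and the harmonic fluctuations around each of them diverge logarithmically. Spin wave calculations and simulations indicate that entropy lifts the degeneracy in favor of stripes and generates a gap that stabilizes them \cite{PH,DMBW,RCRT,CRRT}. Such stripes have been observed in arrays of nanodiscs \cite{Leo}. A thermally generated gap is expected to produce a $T\log T$ term in the magnetization; see \cite{KGR} for a self-consistent calculation in a short range model.

On the mathematical side, Fr\"ohlich and Spencer \cite{FS} established long range order in dimension $d\ge2$ for dipoles with a discrete set of orientations. Giuliani \cite{G} treated continuous dipoles in $d\ge3$, and singled out $d=2$ as unresolved. His proof uses infrared bounds \cite{FSS} and ends with an integral that diverges in the plane. Ground states of dipolar films were studied in \cite{GLL}, and the thermodynamic limit in $d=3$ in an applied field in \cite{J}. To our knowledge, order at positive temperature for continuous dipoles in $d=2$ has remained open.

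In this paper we prove it, and for the physical film we also find the direction of the order and the exact leading correction to its size. The contour argument follows the order-by-disorder scheme developed for short range models by Biskup, Chayes, Kivelson and Nussinov \cite{BCK,BCN}. In \cite{BCK} the selected direction follows from the concavity of the logarithm. Here the off-diagonal part of the dipole tensor contributes with the opposite sign, and two further arguments are needed, one for each kernel. The sharp asymptotics requires a different method, based on Ward identities.

\section{Main results}

Let $\Lambda=(\Z/2L\Z)^2$. To each site we attach a unit vector $S_x$, with uniform a priori distribution, and we set
\begin{equation}
H_\Lambda=\sum_{x,y\in\Lambda}\ \sum_{n\in\Z^2}S_x\cdot W(x-y+2Ln)S_y,\qquad W_{ij}=-\partial_i\partial_jG,\quad W(0)=0 .
\end{equation}
We consider two models.

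\medskip\noindent{\it The Coulomb model.} Here $S_x\in\R^2$ and $G=Y_{\varepsilon_\Lambda}$, where $Y_\varepsilon$ is the Green function of $-\Delta+\varepsilon^2$ on $\R^2$ and $0<\varepsilon_\Lambda\to0$ as $L\to\infty$. This is the model of \cite{G} with $d=2$.

\medskip\noindent{\it The film.} Here $G(x)=1/|x|$ on $\R^3$, so that $W_{ij}(x)=\delta_{ij}|x|^{-3}-3x_ix_j|x|^{-5}$, and the lattice lies in the plane $x_3=0$. The spins may be either planar ($S_x\in\R^2$) or Heisenberg ($S_x\in\R^3$).

\medskip
We write $\av{\cdot}$ for the Gibbs state with weight $e^{-\beta H_\Lambda}$. The staggered spins and the order parameter are
\begin{equation}
\sigma_x=\big((-1)^{x_2}S^1_x,\,(-1)^{x_1}S^2_x\big),\qquad M_\Lambda=\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\av{\sigma_x\cdot\sigma_y}.
\end{equation}

\stmt{Theorem 1 (Long range order in two dimensions).}{For both models there are $b>0$ and $\beta_2<\infty$ such that, for $\beta>\beta_2$,
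\[
\liminf_{L\to\infty}M_\Lambda\ \ge\ \liminf_{L\to\infty}\ \min_{x,y\in\Lambda}\av{\sigma_x\cdot\sigma_y}\ \ge\ 1-\beta^{-b}.
\]}

Together with \cite{G}, this covers all $d\ge2$. That is the whole range, since in $d=1$ the Coulomb dipole kernel vanishes away from the origin.

The interaction of the film is absolutely summable, so its infinite volume Gibbs states are defined by the DLR equations. The words {\it periodic} and {\it ergodic} will refer to translations by $2\Z^2$. For a periodic state $\mu$, let $m_\mu$ be the average of $\mu(\sigma_x)$ over a $2\times2$ cell. Let $\hat W(p)=\sum_{x\in\Z^2}e^{ipx}W(x)$. We shall see that
\begin{equation}\label{disp}
\hat W_{11}(k_1,\pi+k_2)=e_0+\alpha k_1^2+\gamma k_2^2+O(|k|^4),\qquad \alpha,\gamma>0 .
\end{equation}
For the film we put $\kappa=1/(8\pi\sqrt{\alpha\gamma})\approx0.078$. Throughout, $c$ and $C$ denote positive constants independent of $\beta$ and $\Lambda$.

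\stmt{Theorem 2 (Stripes and the $T\log T$ law).}{Consider the film, with $\beta$ large.

(i) For every ergodic Gibbs state $\mu$ there is $e\in\{\pm(1,0),\pm(0,1)\}$ such that
\begin{equation}\label{stripe}
\mu\big(|\sigma_x-e|>\beta^{-1/50}\big)\le \exp(-c\beta^{1/24})\qquad\text{for all }x .
\end{equation}
Each of the four values of $e$ occurs.

(ii) As $\beta\to\infty$, uniformly in the ergodic Gibbs state,
\begin{equation}\label{law}
m_\mu\cdot e=1-\Big(\frac\kappa2+o(1)\Big)\frac{\log\beta}\beta,\qquad |m_\mu|^2=1-(\kappa+o(1))\frac{\log\beta}\beta .
\end{equation}
Both $\liminf_LM_\Lambda$ and $\limsup_LM_\Lambda$ have the same asymptotics as $|m_\mu|^2$.}

In particular, the bound $1-C/\beta$ obtained in \cite{G} for $d\ge3$ is false for the film. We do not prove that the film has exactly four ergodic states. For the Coulomb model we prove that only finitely many directions are selected, but we identify neither these directions nor the optimal $b$.

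Sections III and IV contain the proofs of the two theorems. The required properties of the spin wave free energy are proved in the appendices.

\section{Proof of Theorem 1}

\subsection{Reflection positivity.}

We recall the argument of \cite{FS,G} in a form that covers both models. Put $s_x=S^3_x$, with $s_x=0$ for planar spins. On the plane, $G=\int\varrho(dt)Y_{|t|}$, where $\varrho$ is the unit mass at $\varepsilon_\Lambda$ for the Coulomb model and twice the Lebesgue measure on $\R$ for the film. In the second case $W_{33}=\int\varrho(dt)\,t^2Y_{|t|}$. With $\omega=\sqrt{q^2+t^2}$ and $x_1>y_1$,
\begin{equation}\label{rp}
S_x\cdot W(x-y)S_y=-\int\frac{\varrho(dt)\,dq}{4\pi\omega}\,e^{-\omega(x_1-y_1)+iq(x_2-y_2)}
\big[(\omega S^1_x-iqS^2_x)(\omega S^1_y-iqS^2_y)-t^2s_xs_y\big].
\end{equation}
Reflect across a line between two columns, reversing $S^2$ and $S^3$, and call this map $\Theta$. By (\ref{rp}), the coupling across the line is minus a positive superposition of terms $\Phi\,\overline{\Theta\Phi}$. The sum over periodic images preserves this form: it restricts $q$ to $(\pi/L)\Z$ and produces a positive geometric series in $e^{-2L\omega}$. The same holds for rows. These reflections act on $\sigma$ simply by permuting the sites.

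Let $e_0=\hat W_{11}(0,\pi)$. Let $A=(A_{ij})_{i,j\le2}$ be the in-plane part of $W-e_0$, written in the variables $\sigma$, and let $A_3=W_{33}-e_0$. Then
\[
H_\Lambda-e_0|\Lambda|=\mathcal H:=(\sigma,A\sigma)+(s,A_3s).
\]
The chessboard estimate \cite[Theorem 4.1]{FILS} now gives the following. If $\nu_x$ are compactly supported finite positive measures for $(\sigma_x,s_x)$, even in $s_x$, then
\begin{equation}\label{chess}
\int e^{-\beta\mathcal H}\prod_y\nu_y(d\sigma_y\,ds_y)\le\prod_x\Big(\int e^{-\beta\mathcal H}\prod_y\nu_x(d\sigma_y\,ds_y)\Big)^{1/|\Lambda|}.
\end{equation}

\subsection{Ground states and dispersion relation.}

From now on $\hat W$ without indices denotes the in-plane $2\times2$ block. Write $\int d\rho_r$ for $\sum_{q\in r+2\pi\Z}\int\varrho(dt)/(2\omega)$. Sum (\ref{rp}) over $x_2$ by the Poisson formula, and over $x_1\ne0$ as a geometric series. The column $x_1=0$ contributes a diagonal matrix independent of $p_1$. The result is
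\begin{equation}\label{rep}
\hat W(p)=\begin{pmatrix}\hat W_{11}(0,p_2)&0\\0&\hat W_{22}(\pi,p_2)\end{pmatrix}
+\int d\rho_{p_2}\frac{\phi\,\phi^T}{\sinh^2\frac\omega2+\sin^2\frac{p_1}2},\qquad
\phi=\begin{pmatrix}\omega\,(\coth\frac\omega2)^{1/2}\sin\frac{p_1}2\\ q\,(\tanh\frac\omega2)^{1/2}\cos\frac{p_1}2\end{pmatrix}.
\end{equation}
Put $\xi=\sin^2(k_1/2)$, $\zeta=\sin^2(k_2/2)$ and $a(\xi,\zeta)=\hat W_{11}(k_1,k_2+\pi)-e_0$. The blocks $A_1:=A_{11}$ and $A_2:=A_{22}$ are convolutions, with symbols $A_1(k)=a(\xi,\zeta)$ and $A_2(k)=a(\zeta,\xi)$. Since $\hat W_{22}(p_1,p_2)=\hat W_{11}(p_2,p_1)$, the diagonal entries of (\ref{rep}) read
\begin{align}
a(\xi,\zeta)-a(0,\zeta)&=\int d\rho_{k_2+\pi}\ \omega^2\coth\frac\omega2\ \frac{\xi}{\sinh^2\frac\omega2+\xi},\label{a1}\\
a(\xi,\zeta)-a(\xi,0)&=\int d\rho_{k_1}\ q^2\tanh\frac\omega2\ \frac{\zeta}{\cosh^2\frac\omega2-\zeta}.\label{a2}
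\end{align}
Thus $a(0,0)=0$, and $a$ is increasing and concave in $\xi$, and increasing and convex in $\zeta$. Moreover $c(\xi+\zeta)\le a\le C(\xi+\zeta)$, uniformly in $\varepsilon_\Lambda\le1$. Away from $p=0$ the matrix $\hat W(p)-e_0$ is smooth, and it converges locally uniformly as $\varepsilon_\Lambda\to0$. In particular (\ref{disp}) holds.

Dropping the integral in (\ref{rep}) gives $\hat W(p)-e_0\ge c\,{\rm diag}(\cos^2\frac{p_2}2,\sin^2\frac{p_2}2)$. We average this with the bound obtained by exchanging the axes. Since a nonnegative $2\times2$ matrix is at most twice its diagonal, we get
\begin{equation}\label{ell}
c(-\Delta)\le A\le C(-\Delta),
\end{equation}
where $\Delta$ is the lattice Laplacian. The lower bound is the two-dimensional case of the dispersion estimate of \cite{G}.

For the film, let $\Sigma=\sum_{x\ne0}|x|^{-3}>5$. The function $|x|^{-3}$ is a mixture of Gaussians, and the Fourier series of a Gaussian on $\Z$ is positive and minimal at $\pi$. Hence $\hat W_{33}(p)\ge\hat W_{33}(\pi,\pi)=(2^{-1/2}-1)\Sigma$. Also $e_0\le\hat W_{11}(0,0)=-\Sigma/2$. Therefore $1\le A_3\le C$. In all cases the ground states are $\sigma_x\equiv v_\theta:=(\cos\theta,\sin\theta)$.

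\subsection{Infrared bounds.}

Apply (\ref{chess}) to the a priori measures translated by vectors $h_x\in\R^2$. Since $A$ annihilates constants, we obtain Gaussian domination: for $f:\Lambda\to\R^2$ with zero sum,
\begin{equation}\label{gd}
\av{e^{(f,\sigma)}}\le e^{(f,A^{-1}f)/4\beta}.
\end{equation}
If $(f,\sigma)=\sum_bj_b\cdot\nabla_b\sigma$, a sum over bonds, then $(f,A^{-1}f)\le C\sum_b|j_b|^2$ by (\ref{ell}). Choosing a component and a sign on each bond and using Chebyshev's inequality, we find for any set $X$ of bonds
\begin{equation}\label{bonds}
{\rm Prob}\big(|\nabla_b\sigma|>r\text{ for all }b\in X\big)\le(4e^{-c\beta r^2})^{|X|}.
\end{equation}

For Heisenberg spins, $\mathcal H-\frac12(s,s)$ dominates a multiple of the nearest neighbor energy of the unit vectors $(\sigma_x,s_x)$. Integrating along a spanning tree, its partition function is at most $(C/\beta)^{|\Lambda|-1}$. That of $\mathcal H$ is at least $(c/\beta)^{|\Lambda|}$, as one sees by confining the spins within $\beta^{-1/2}$ of a ground state. So (\ref{chess}) gives, for large $L$ and any $X\subset\Lambda$,
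\begin{equation}\label{third}
\Big\langle\prod_{x\in X}e^{\beta s_x^2/2}\Big\rangle_{\beta,\Lambda}\le C^{|X|}.
\end{equation}

\subsection{The spin wave free energy.}

We write $\int_k$ for the normalized integral over $[-\pi,\pi]^2$. A prime denotes evaluation at $k'=k+(\pi,\pi)$. The operator $B=A_{12}+A_{21}$ maps $e^{ikx}$ to $B(k)e^{ik'x}$, where
\[
B(k)=\hat W_{12}(k_1+\pi,k_2)+\hat W_{12}(k_1,k_2+\pi)=B(k').
\]
This function is odd in each of $k_1,k_2$. The restriction of $A$ to fields parallel to $v_\theta^\perp$ is
\[
A_\theta=N-\sin\theta\cos\theta\,B,\qquad N=\sin^2\theta\,A_1+\cos^2\theta\,A_2 .
\]
It splits into $2\times2$ blocks labelled by $\{k,k'\}$. With $\tau=\sin^2\theta\cos^2\theta$, define
\begin{equation}\label{F}
F(\theta)=\frac14\int_k\log(NN'-\tau B^2),
\end{equation}
using the limiting symbols ($\varepsilon_\Lambda\to0$) in the Coulomb model. Exchanging $k_1$ and $k_2$ exchanges $A_1$ and $A_2$. Symmetrizing $\log N$ in this way gives
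\begin{equation}\label{gl}
4\big(F(\theta)-F(0)\big)=\int_k\log\Big(1+\tau\frac{(A_1-A_2)^2}{A_1A_2}\Big)+\int_k\log\Big(1-\tau\frac{B^2}{NN'}\Big).
\end{equation}
The two terms have opposite signs. The appendices prove that they do not cancel.

\stmt{Lemma 1.}{For the Coulomb model, $F$ is real analytic and not constant. For the film, $F(\theta)-F(0)\ge10^{-3}\sin^22\theta$.}

Hence the set $\mathcal M$ of minimizers is finite, and $F(\theta)-\min F\ge c\,{\rm dist}(\theta,\mathcal M)^{j}$ for some $j$. For the film, $\mathcal M$ consists of the four axis directions and $j=2$.

Put $r_\beta=10\beta^{-5/12}$, and let $U_\theta$ be the set of spins with $|\sigma-v_\theta|\le r_\beta$ and $|s|\le r_\beta$.

\stmt{Lemma 2.}{For large $\beta$ and every $\theta$,
\[
\limsup_{L\to\infty}\frac1{|\Lambda|}\log{\rm Prob}(\text{all spins lie in }U_\theta)\le-\big(F(\theta)-\min F\big)+C\beta^{-1/4}.
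\]}

\prf Use the coordinates $u_x=\sigma_x\cdot v_\theta^\perp$ and, for Heisenberg spins, $s_x$. On $U_\theta$ the Jacobian is $1+O(r_\beta^2)$, and $\sigma_x-v_\theta=u_xv_\theta^\perp+O(r_\beta^2)$. The operator $A$ annihilates constants and is bounded on $\ell^2$; no summability of its kernel is needed. Therefore
\[
\beta\mathcal H=\beta\big(u,(A_\theta+\beta^{-1})u\big)+\beta(s,A_3s)+O(\beta r_\beta^3|\Lambda|),\qquad \beta r_\beta^3=O(\beta^{-1/4}).
\]
We bound the restricted partition function from above by extending the Gaussian integral to all real values.

To bound the full partition function from below, take $\theta\in\mathcal M$ and restrict to $|u_x|,|s_x|\le r_\beta/2$. By (\ref{ell}), the Gaussian variances are at most $C\beta^{-1}\log\beta$ for large $L$. For a centered Gaussian vector, ${\rm Prob}(|X_i|\le r\ \forall i)\ge\prod_i{\rm Prob}(|X_i|\le r)$ \cite{S}. So the restriction costs at most a factor $e^{-|\Lambda|/\beta}$.

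The integral over $s$ cancels in the ratio of the two bounds. Finally, $(2|\Lambda|)^{-1}\log\det(A_\theta+\beta^{-1})$ converges as a Riemann sum, and by (\ref{ell}) its limit lies between $F(\theta)$ and $F(\theta)+C\beta^{-1}\log\beta$. \eop

\subsection{The contour argument.}

Let $\ell_0=\lceil\beta^{1/24}\rceil$. Cut each coordinate circle into intervals of length between $\ell_0$ and $2\ell_0$. This divides $\Lambda$ into blocks. Fix a grid of angles with spacing between $\frac12\beta^{-5/12}$ and $\beta^{-5/12}$. A block is {\it bad} if one of the following holds:
\begin{enumerate}
\item $|\nabla_b\sigma|>\beta^{-11/24}$ for a bond with an endpoint in the block;
\item $|s_x|>\beta^{-11/24}$ at one of its sites;
\item all its spins lie in $U_\theta$ for a grid angle with $F(\theta)>\min F+\beta^{-1/24}$.
\end{enumerate}
Let $\beta$ be large and $L\ge L_0(\beta)$. For each type, the probability that $n$ given blocks are all of that type is at most $\exp(-cn\beta^{1/24})$. For type 1 this follows from (\ref{bonds}), since a bond touches at most two blocks. For type 2 it follows from (\ref{third}). For type 3, once the angles are chosen, (\ref{chess}) and Lemma 2 give a factor $\exp(-\frac12\beta^{-1/24})$ for each site. In all three cases the number of choices per block is polynomial in $\beta$. Among $n$ bad blocks at least $n/3$ share a type, so
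\begin{equation}\label{bad}
{\rm Prob}(n\text{ given blocks are bad})\le\exp(-cn\beta^{1/24}).
\end{equation}

If neither 1 nor 2 holds, $\sigma$ varies by at most $4\ell_0\beta^{-11/24}$ in the block, so all its spins lie in $U_\theta$ for some grid angle. By Lemma 1 there is therefore $b_0>0$ such that, in a good block, all $\sigma_x$ are within $\beta^{-b_0}$ of a single $v_\theta$ with $\theta\in\mathcal M$. For the film we can take $b_0=1/50$. Adjacent good blocks have the same $\theta$, because they share a bond.

Suppose that the blocks of $x$ and $y$ are not joined by a path of good blocks. Then, for some $n\ge1$, there is a $*$-connected set of $n$ bad blocks within block distance $n$ of one of them. This includes the case of contours that wind around the torus. There are at most $C^n$ such sets, so (\ref{bad}) yields
\begin{equation}\label{peierls}
{\rm Prob}\big(\exists\,\theta\in\mathcal M:\ |\sigma_x-v_\theta|\le\beta^{-b_0},\ |\sigma_y-v_\theta|\le\beta^{-b_0}\big)\ge1-\exp(-c\beta^{1/24})
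\end{equation}
for all $x,y$. Theorem 1 follows, with any $b<b_0$.

\section{Proof of Theorem 2}

\subsection{From the torus to all periodic Gibbs states.}

That chessboard estimates constrain all periodic states was observed in \cite{BK}; see also \cite{HP}. We use the following version.

\stmt{Lemma 3.}{Let $Y\ge0$ be a bounded local function, and let $Y_i$ be its translates by $n\Z^2$, with $n$ even. Suppose that $\av{\prod_{i\in X}Y_i}\le q^{|X|}$ for all $X$ and all large $L\in n\Z$. Then $\mu(Y)\le q$ for every periodic Gibbs state $\mu$ of the film.}

\prf Let $t>0$. Expanding $\prod_i(1+tY_i)$ shows that adding $\sum_i\log(1+tY_i)$ to $-\beta H$ raises the pressure per $n\times n$ cell by at most $\log(1+tq)$. For an absolutely summable interaction, periodic Gibbs states attain the supremum in the variational formula for the pressure \cite[Chapter 15]{Ge}. So the increase is at least $\mu(\log(1+tY))$. Now let $t\downarrow0$. \eop

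With $n$ a large multiple of $2\ell_0$, the lemma transfers (\ref{bad}), and hence (\ref{peierls}), to $\mu$. It also gives $\mu(e^{\beta s_x^2/2})\le C$.

Next take $Y=e^{(f,\sigma)}$, where $f$ has finite support and zero sum, and call its translates $f_i$. The eigenvalues of the circulant matrix $(f_i,A^{-1}f_j)$ are Riemann sums of mesh $2\pi/n$ for the Fourier integral that defines $(f,A^{-1}f)$ on $\Z^2$. The integrand is bounded, by (\ref{ell}), and is continuous except at two points. Letting $n\to\infty$ we obtain (\ref{gd}) for $\mu$, with the same constant. By approximation it extends to all $f$ with zero sum and $\sum|x|^{1/2}|f_x|<\infty$. Consequently, in $L^p(\mu)$,
\begin{equation}\label{mom}
\|(f,\sigma)\|_p^2\le\frac{Cp}\beta\,(f,(-\Delta)^{-1}f),\qquad\|s_x\|_p^2\le\frac{Cp}\beta .
\end{equation}

Let $\mu$ be ergodic, let $\delta=\beta^{-1/50}$, and let $\pi_e$ be the cell average of $\mu(|\sigma_x-e|\le\delta)$. Average (\ref{peierls}) over $x,y$ in a large box. The ergodic theorem gives $\max_e\pi_e\ge\sum_e\pi_e^2\ge1-\exp(-c\beta^{1/24})$, which proves (\ref{stripe}).

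Limit points of the torus states are periodic Gibbs states, and these are mixtures of ergodic Gibbs states \cite[Chapter 14]{Ge}. So ergodic states exist. Spin reversal and the exchange of the axes then produce all four values of $e$. This proves (i).

\subsection{Ward identities.}

Fix an ergodic Gibbs state with $e=(1,0)$, and write $\sigma_x=(1-z_x,u_x)$. For a field $f_x$ covariant under $2\Z^2$, let $[f]$ be the cell average of $\mu(f_x)$. Put
\[
\epsilon^2=[u^2]+\beta^{-1}\log\beta .
\]
Fix $0<\eta<1/4$, and let $\ell$ be an odd integer nearest to $\beta^{1/2+\eta}$. Let $\chi$ be the uniform probability on the centered square of side $\ell$, and set
\[
P=\chi*\chi,\qquad w=P*u .
\]
We write $\simeq$ for equality up to $o(\epsilon^2)$ as $\beta\to\infty$, at fixed $\eta$ and uniformly in $\mu$. Our aim is to show that the modes with $|k|\lesssim1/\ell$ are negligible:
\begin{equation}\label{goal}
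[wu]\simeq0 .
\end{equation}

Let $\partial_x$ generate the rotations of $\sigma_x$. Integration by parts in the DLR equation at $x$ gives the Ward identity $\mu(\partial_xg)=2\beta\mu(gT_x)$, where $T_x=\frac12\partial_x\mathcal H$, that is,
\begin{equation}\label{T}
T=(1-z)(A_2u-A_{21}z)-u\,(A_{12}u-A_1z).
\end{equation}

We need the operator $K$ that maps $e^{ikx}$ to $B(k)(A_2+A_2')^{-1}e^{ik'x}$. It is real and symmetric, it has $K_{xx}=0$ because $B(k)$ is odd in $k_1$, and
\begin{equation}\label{K}
KA_2+A_2K=B .
\end{equation}
Let $O$ denote any of $A_{ij},B,K$. Its kernel has zero row and column sums, and $\sum_y|O_{xy}||x-y|^{1-\eta}<\infty$. For $K$ this follows from Wiener's lemma in the corresponding weighted algebra, since $A_2+A_2'\ge c$.

\medskip\noindent{\it Error terms.} Define
\[
D_{xy}=|\sigma_x-\sigma_y|+|s_x|+|s_y|,\qquad D_x^4=\sum_{y\ne x}\big(|x-y|^{-3}+|K_{xy}|\big)D_{xy}^4 .
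\]
By (\ref{mom}), $\|D_{xy}\|_p^2\le Cp\beta^{-1}\log(2+|x-y|)$ and $\|D_x\|_p^2\le Cp/\beta$. The constraint $2z=u^2+s^2+z^2$ implies
\begin{equation}\label{z}
z_y-z_x=u_x(u_y-u_x)+O\big((z_x+D_{xy})D_{xy}\big).
\end{equation}
Outside the exceptional event in (\ref{stripe}) it also implies $z\le u^2+s^2\le\delta|u|+CD^2$. In particular $[z]\le C\epsilon^2$. Inserting (\ref{z}) in (\ref{T}),
\begin{equation}\label{T2}
T=A_2u-u\,Bu+O\big((z+D)D\big).
\end{equation}
Since $\epsilon^2\ge1/\beta$, H\"older's inequality gives
\begin{equation}\label{hol}
\mu(|VX|)\le C\epsilon^2\|X\|_{\log\beta}\qquad\text{if }|V|\le C\text{ and }\mu(|V|)\le C\epsilon^2 .
\end{equation}
Set $E(f)=\beta[wf]$. We shall use two rules. The first is
\begin{equation}\label{r1}
\beta\big[\,|w|(z+D)D^2\big]\le C\epsilon\beta^{-1/2}+C\delta\epsilon^2\log\beta\simeq0 .
\end{equation}
The second is
\begin{equation}\label{r2}
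E(f\,Og)\simeq E(g\,O^Tf)\qquad\text{if }f,g\text{ are bounded and }\sup_{x,y}\mu(|f_xg_y|)\le C\epsilon^2 .
\end{equation}
Indeed, by periodicity the difference of the two sides is $\beta[\sum_yO_{xy}(w_x-w_y)f_xg_y]$. Since $\sum_xP_x^2\le\ell^{-2}$, (\ref{mom}) gives
\[
\|w_x-w_y\|_{\log\beta}\le C\sqrt{\frac{\log\beta}\beta}\,\min\Big\{\frac{|x-y|}\ell,\sqrt{\log(2+|x-y|)}\Big\}\le C_\eta\,\beta^{-1-\eta/5}|x-y|^{1-\eta},
\]
and (\ref{r2}) follows from (\ref{hol}).

The next lemma says that the gradients have the spin wave covariance even in the presence of the weight $wu$.

\stmt{Lemma 4.}{Uniformly in $x,y,y'$, with $R=2+|y-x|+|y'-x|$,
\[
\beta\mu\big(w_xu_x(u_y-u_x)(u_{y'}-u_x)\big)=\tfrac12[wu]\,\big(1_y-1_x,\,A_2^{-1}(1_{y'}-1_x)\big)+o(\epsilon^2)R^{1/2}.
\]}

\prf By (\ref{hol}), the left side and the main term are $O(\epsilon^2\log\beta\log R)$. So we may assume $R\le\log^4\beta$.

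Let $f=1_{y'}-1_x$ and $n=\log^{14}\beta$. The function $\hat f/(A_2+n^{-1})$ has H\"older-$\frac12$ norm at most $Cn^2R$. Hence a Fej\'er mean $\hat h$, whose degree is a power of $\log\beta$, approximates it uniformly within $1/n$. By (\ref{ell}), $h$ and the remainder $g=f-A_2h$ satisfy
\[
\max|h|\le C\log R,\qquad\sum|h|\le(\log\beta)^C,\qquad(g,(-\Delta)^{-1}g)\le CR^2/n\le C\log^{-6}\beta .
\]
Put $V=w_xu_x$, $X=u_y-u_x$ and $\partial_h=\sum_ih_i\partial_i$. The Ward identity reads
\[
2\beta\mu\big(VX\,(h,T)\big)=\mu(V\partial_hX)+\mu(X\partial_hV).
\]

On the left, $(h,T)=(f,u)-(g,u)+(h,T-A_2u)$. By (\ref{hol}) and (\ref{mom}), the second term contributes $O(\epsilon^2\log^{-2}\beta\,\sqrt{\log R})$. By (\ref{hol}), (\ref{T2}) and (\ref{stripe}), the third contributes $O(\epsilon^2\delta(\log\beta)^C)$.

On the right, the Schwarz inequality gives $\mu(X\partial_hV)=O(\epsilon\beta^{-1/2}\log^{3/2}R)$. Moreover $\mu(V\partial_hX)=\mu(V)(h_y-h_x)+O(\delta\epsilon^2\log R)$. The bound on $g$ gives $h_y-h_x=(1_y-1_x,A_2^{-1}f)+o(1)$. Finally $\mu(V)=[wu]+O(\epsilon\beta^{-1/2})$, and $\epsilon\beta^{-1/2}=o(\epsilon^2)$. \eop

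\noindent{\it First identity.} Take $g=w_x$ in the Ward identity. As $P_0=\ell^{-2}\simeq0$, we get $E(T)\simeq0$. We evaluate the terms of (\ref{T}).

Let $\nu$ be the spectral measure of the positive definite function $y\mapsto[u_xu_{x+y}]$. By (\ref{gd}), away from $k=0$,
\begin{equation}\label{ir}
d\nu\le\frac1{2\beta}\big(\hat W(k_1+\pi,k_2)-e_0\big)^{-1}_{22}\,\frac{dk}{(2\pi)^2}\le\frac1{2\beta}\Big(\frac1{A_2(k)}+C\Big)\frac{dk}{(2\pi)^2},
\end{equation}
because $\hat W_{12}(k_1+\pi,k_2)=O(|k|^2)$ and $\hat W_{11}(\pi,0)>e_0$. Thus $0\le E(A_2u)=\beta\int\hat PA_2\,d\nu\le C\ell^{-2}$. By (\ref{r2}),
\[
E(A_{21}z)\simeq0,\qquad E(uA_{12}u)\simeq\tfrac12E(uBu),\qquad E(zA_{21}z)\simeq\tfrac12E(zBz),\qquad E(uA_1z)\simeq E(zA_1u).
\]
For symmetric $O$ and $f,g\in\{u,z\}$, rule (\ref{r2}) also gives
\[
E(f\,Og)\simeq-\tfrac12E\Big(\sum_yO_{xy}(f_y-f_x)(g_y-g_x)\Big),
\]
since the sum equals $O(fg)-f\,Og-g\,Of$. Using (\ref{z}), (\ref{r1}) and Lemma 4, we obtain $E(zBz)\simeq0$ and $E(zA_iu)\simeq\frac12[wu]\int_kA_i/A_2$. Altogether,
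\begin{equation}\label{w1}
E(uBu)\simeq[wu]\Big(\int_k\frac{A_1}{A_2}-1\Big).
\end{equation}

\noindent{\it Second identity.} Take $g=w_x(Ku)_x$. Since $K_{xx}=0$, we get $E((Ku)T)\simeq0$. By (\ref{T2}) and (\ref{r1}) this means
\[
E\big((Ku)(A_2u)\big)\simeq E\big(u(Ku)(Bu)\big).
\]
By (\ref{r2}), the left side is $\simeq E(uKA_2u)$ and also $\simeq E(uA_2Ku)$. By (\ref{K}) it is therefore $\simeq\frac12E(uBu)$. The right side is given by Lemma 4. Symmetrizing in $k\leftrightarrow k'$, we find
\begin{equation}\label{w2}
E(uBu)\simeq[wu]\int_k\frac{B^2}{A_2(A_2+A_2')}=\frac12[wu]\int_k\frac{B^2}{A_2A_2'} .
\end{equation}

Expanding (\ref{gl}) at $\theta=0$ shows that
\[
F''(0)=\int_k\frac{A_1}{A_2}-1-\frac12\int_k\frac{B^2}{A_2A_2'} .
\]
So the difference of (\ref{w1}) and (\ref{w2}) is $F''(0)[wu]\simeq0$. By Lemma 1, $F''(0)>0$, and (\ref{goal}) follows.

\subsection{The order parameter.}

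We have $0\le1-\hat P\le\min(1,C\ell^2|k|^2)$. By (\ref{goal}), (\ref{ir}) and (\ref{disp}),
\[
[u^2]=[wu]+\int(1-\hat P)\,d\nu\le o(\epsilon^2)+\frac{\log\ell+C}{4\pi\beta\sqrt{\alpha\gamma}} .
\]
Hence $\epsilon^2=O(\beta^{-1}\log\beta)$ and $[u^2]\le(1+2\eta+o(1))\,\kappa\beta^{-1}\log\beta$.

For the lower bound we use Mermin's argument \cite{M}. For finitely supported real $g,h$, expand $\mu(((g,u)-\beta\partial_h\mathcal H)^2)\ge0$ and integrate by parts:
\[
\mu\big((g,u)^2\big)\ge2\sum_xg_xh_x\,\mu(\sigma^1_x)-2\beta\mu\big((h\sigma^\perp,A\,h\sigma^\perp)\big)+2\beta\sum_xh_x^2\,\mu\big(\sigma_x\cdot(A\sigma)_x\big),
\]
where $\sigma^\perp=(-u,1-z)$. Average over the four translates of $(g,h)$ by a cell. The left side becomes $\int|\hat g|^2d\nu$. The last term becomes a positive multiple of $[\sigma\cdot A\sigma]\ge0$, and we drop it. The resulting inequality extends to continuous $\hat g,\hat h$.

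Choose an even $\hat g$ with values in $[0,1]$, equal to $0$ for $|k|\le\beta^{-1/2+\eta}$ and to $1$ for $|k|\ge2\beta^{-1/2+\eta}$. Put $\hat h=\hat g/(2\beta A_2)$. Writing $\sigma^\perp=(0,1)-(u,z)$ and using (\ref{ell}) and (\ref{mom}), for large $\beta$,
\[
\mu\big((h\sigma^\perp,A\,h\sigma^\perp)\big)\le(1+\eta)(h,A_2h)+C_\eta\big(\epsilon^2(h,-\Delta h)+\beta^{-1}(h,h)\big)\le(1+2\eta)(h,A_2h).
\]
Therefore $[u^2]\ge(1-3\eta)(g,h)\ge(1-5\eta)\kappa\beta^{-1}\log\beta$ for large $\beta$. Since $\eta$ is arbitrary,
\[
[u^2]=(\kappa+o(1))\beta^{-1}\log\beta .
\]
Now $2[z]=[u^2]+[s^2]+[z^2]\simeq[u^2]$, and $[u]^2\le[(\chi*u)^2]=[wu]\simeq0$. This proves (\ref{law}).

It remains to consider $M_\Lambda$. Pass to a subsequence along which the torus states converge; the limit is a mixture of ergodic Gibbs states. By convexity, $M_\Lambda\le\av{||Q|^{-1}\sum_{x\in Q}\sigma_x|^2}$ for any square $Q$ of even side. Let first $L$ and then $Q$ grow. This bounds $\limsup M_\Lambda$ by an average of $|m_\mu|^2$.

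Conversely, let $e_*$ be the axis vector closest to $\sigma_0$. By (\ref{peierls}),
\[
M_\Lambda^{1/2}\ge\frac1{|\Lambda|}\sum_x\av{\sigma_x\cdot e_*}\ge\frac1{|\Lambda|}\sum_x\av{\max_e\sigma_x\cdot e}-2\exp(-c\beta^{1/24}).
\]
The limit of the last average is at least an average of $m_\mu\cdot e$. This completes the proof of Theorem 2.

\appendix

\section{The free energy of the Coulomb model is not constant}

We show that $F$, as a function of $t=\cos2\theta$, continues analytically beyond $t=1$ and is not constant there. Put
\[
r=\frac{A_2-A_1}{A_1+A_2},\qquad h=\frac{B^2}{(A_1+A_2)(A_1'+A_2')},\qquad Q_k(t)=(1+tr)(1+tr')+(t^2-1)h .
\]
Up to an additive constant, $4F=f(t):=\int_k\log Q_k(t)$. By (\ref{ell}), the coefficients of $Q_k$ are bounded and $Q_k\ge c$ on $[-1,1]$. So $F$ is real analytic.

In the limit $\varepsilon_\Lambda\to0$, (\ref{a1}) and (\ref{a2}) give
\[
a(1,0)=\sum_{j\ge1\ \rm odd}\frac{2\pi j}{\sinh\pi j}>0.54,\qquad a(0,1)=\sum_{j\ge2\ \rm even}\frac{2\pi j}{\sinh\pi j}<0.048,\qquad a(1,1)=2a(1,0).
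\]
Let $\lambda=\sup_{0<\zeta<1}a(\zeta,0)/a(0,\zeta)$, so that $11<\lambda<\infty$. By monotonicity, convexity in the second variable and concavity in the first,
\[
a(\zeta,\xi)\le a(\zeta,0)+\xi\,a(1,1)\le\lambda\big\{a(0,\zeta)+\xi\,(a(1,0)-a(0,1))\big\}\le\lambda\,a(\xi,\zeta).
\]
Thus $|r|\le1/t_*$, where $t_*=(\lambda+1)/(\lambda-1)\in(1,6/5)$. If $\zeta\ge1/2$, then $A_2\ge a(1,0)/2\ge A_1/4$. Since $\zeta'=1-\zeta$, it follows that $\max(r,r')\ge-3/5$. We draw three conclusions.

First, $Q_k(t)\ge(1-t/t_*)^2$ for $1\le t<t_*$. So $f$ is analytic along $[-1,t_*)$.

Second, the $Q_k$ have no nonreal zeros in some fixed disc around $t_*$. Otherwise a limit of these polynomials would have a double zero at $t_*$. But a zero at $t_*$ forces $h=0$ in the limit, and only one of the factors $1+t_*r$, $1+t_*r'$ can vanish.

Third, real zeros do accumulate at $t_*$. On the line $k_2=0$ we have $h=0$, and by the definition of $\lambda$ the zero $-1/r$ comes arbitrarily close to $t_*$. It is then simple, so it persists for nearby $k$. Hence, for every $d>0$, a set of $k$ of positive measure has a zero in $[t_*,t_*+d/2]$.

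Take $t_0=t_*-d$, with $d$ so small that all zeros within distance $2d$ of $t_0$ are real and at least $t_*$. Then
\[
-\frac{f^{(j)}(t_0)}{(j-1)!}=\int_k\ \sum_{t:\,Q_k(t)=0}(t-t_0)^{-j}\ge c_d\,(3d/2)^{-j}-2(2d)^{-j},\qquad c_d>0 .
\]
This is positive for large $j$. By analyticity, $f$ is not constant on $[-1,1]$.

\section{The free energy of the film is minimal on the axes}

We prove that the first term in (\ref{gl}) is at least $0.676\,\tau$, and that the second is at least $-\frac{48}{73}\tau\ge-0.658\,\tau$. Since $4\tau=\sin^22\theta$, this gives Lemma 1 for the film.

\subsection{Bounds on the dispersion relation.}

Let $K_0,K_1$ be the modified Bessel functions, and put $\psi(z)=z^2K_0(z)+zK_1(z)$. Then
\[
\int_\R\frac{e^{-n\omega}}\omega\,dt=2K_0(n|q|),\qquad\int_\R\omega e^{-n\omega}dt=\frac2{n^2}\psi(n|q|).
\]
We use the following values, rounded to the last digit shown:
\[
K_0(\pi)=0.02951,\quad K_0(2\pi)=0.000917,\quad\psi(\pi)=0.3978,\quad\psi(2\pi)=0.0424,\quad\psi(3\pi)=0.0032 .
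\]
Tails of series are controlled by the fact that $e^zK_0(z)$ and $e^zK_1(z)$ decrease. In particular $\psi(z+\pi)\le\psi(z)/10$ for $z\ge2\pi$. Expanding (\ref{a1}) and (\ref{a2}) in powers of $e^{-\omega}$,
\[
a(1,0)=16\sum_{m,n\ge1\ \rm odd}\frac{\psi(\pi mn)}{n^2}>6.41,\qquad a(0,1)=16\sum_{m\ge1}\ \sum_{n\ge1\ \rm odd}(2\pi m)^2K_0(2\pi mn)<0.585 .
\]
Next, $\tanh\frac\omega2/\cosh^2\frac\omega2\ge4e^{-\omega}-16e^{-2\omega}$. So a pair $\pm q$ contributes at least $16q^2(K_0(q)-4K_0(2q))\zeta$ to (\ref{a2}). With $q=\pi$ and $q=2\pi$ this gives $a(1,\zeta)\ge6.41+4.07\zeta$ and $a(0,\zeta)\ge0.57\zeta$. By concavity in $\xi$,
\begin{equation}\label{lo}
a(\xi,\zeta)\ge6.41\,\xi+0.57\,\zeta+3.5\,\xi\zeta .
\end{equation}

For an upper bound, drop $\xi$ from the denominator in (\ref{a1}). The term labelled by $q\neq0$ is then at most $\xi I(|q|)$, where
\[
I(q)=\int_\R\frac{\omega\cosh\frac\omega2}{\sinh^3\frac\omega2}\,dt=8\sum_{n\ge1}\psi(nq)
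\]
is decreasing. The Fourier transform of $\psi(|z|)$ is $\pi(2-y^2)(1+y^2)^{-5/2}$, and $\psi(0)=1$. So the Poisson formula gives $I(p)\le8\pi/p-4$ for $0<p\le\pi$. The other points of $p+2\pi\Z$ contribute at most $\sum_{j\ge1}I(\pi j)\le8\sum_{j\ge1}j\,\psi(\pi j)<4$. Using also the convexity of $a(0,\zeta)$, we obtain
\begin{equation}\label{up}
A_1(k)\le0.59\,\zeta+\frac{2\pi k_1^2}p\qquad\text{for }p=\pi-k_2\in(0,\pi).
\end{equation}

\subsection{The positive term.}

This term is concave in $\tau\in[0,\frac14]$ and vanishes at $\tau=0$. It is therefore at least $4\tau\mathcal G$, where
\[
\mathcal G=\int_k\log\frac{(A_1+A_2)^2}{4A_1A_2}.
\]
Put $\lambda=10.8$, $U=\sqrt{\lambda-1}$ and $k_1=v\sqrt{0.59\,\zeta p/2\pi}$, where $\zeta=\cos^2(p/2)$. For $0\le v<U$ we have $k_1<\pi$, and (\ref{lo}), (\ref{up}) give
\[
A_1\le0.59\,\zeta(1+v^2)<0.59\,\zeta\lambda\le A_2 .
\]
This region is disjoint from its image under $k_1\leftrightarrow k_2$. Hence
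\[
\mathcal G\ge\frac2{\pi^2}\sqrt{\frac{0.59}{2\pi}}\int_0^\pi\sqrt p\,\cos\frac p2\,dp\int_0^U\log\frac{(\lambda+1+v^2)^2}{4\lambda(1+v^2)}\,dv .
\]
Four terms of the cosine series show that the first integral exceeds $1.99$. The second equals
\[
4\sqrt{\lambda+1}\,\arctan\frac U{\sqrt{\lambda+1}}-2\arctan U-2U>1.37 .
\]
Thus $\mathcal G>0.169$, as required.

\subsection{The negative term.}

By (\ref{lo}), $N\ge6.98(\vartheta\xi+\bar\vartheta\zeta)+3.5\,\xi\zeta$, where $6.98\,\vartheta=6.41\sin^2\theta+0.57\cos^2\theta$ and $\bar\vartheta=1-\vartheta$. Multiply by the same bound at $k'$, and use $\xi\zeta'+\xi'\zeta\ge\xi\xi'+\zeta\zeta'$. Since $6.98\cdot10.48>73$,
\begin{equation}\label{NN}
NN'\ge\tfrac{73}4\big(\vartheta\sin^2k_1+\bar\vartheta\sin^2k_2\big).
\end{equation}
The quantity $\Omega=4\vartheta\bar\vartheta$ satisfies $0.29+0.71\cdot4\tau\le\Omega\le1$. It follows that $4\tau\le1.01\,\Omega^{3/2}$.

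We have $B(k)=\mathcal B(k_1+\pi,k_2)$, where
\[
\mathcal B(p)=24\sum_{\substack{m,n\ge1\\ m+n\ \rm even}}c_{mn}\sin mp_1\,\sin np_2,\qquad c_{mn}=\frac{mn}{(m^2+n^2)^{5/2}} .
\]

\medskip\noindent{\it A pointwise bound.} Writing $(m^2+n^2)^{-5/2}$ as a mixture of Gaussians shows that $\mathcal B(p_1,p_2)$ is a positive semidefinite kernel. So $\mathcal B(p_1,p_2)^2\le\mathcal B(p_1,p_1)\,\mathcal B(p_2,p_2)$. The identity $W_{12}(i+j,i-j)=2^{-5/2}(W_{11}-W_{22})(i,j)$ gives
\[
\sqrt8\,\mathcal B(p,p)=a(y,1)-a(0,1-y),\qquad y=\sin^2p .
\]
We estimate $a(y,1)-a(0,1)$ from (\ref{a1}). After the substitution $v=\sinh(t/2)$, the term $q=0$ is at most $4y\int dv/(v^2+y)=4\pi\sqrt y$. The other terms add at most $2y\sum_{m\ge1}I(2\pi m)\le0.695\,y$. By convexity and (\ref{a2}), $a(0,1)-a(0,1-y)\le y\,a(0,1)\coth^2\pi\le0.59\,y$. Since $(4\pi+1.285)^2<192$, we conclude that $\mathcal B^2\le24|\sin p_1\sin p_2|$.

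By (\ref{NN}), the quantity $X=\tau B^2/(NN')$ therefore satisfies $X\le\frac{24}{73}\cdot4\tau/\sqrt\Omega\le\Omega/3$. Hence
\begin{equation}\label{logb}
-\log(1-X)\le(1+0.22\,\Omega)X .
\end{equation}

\noindent{\it An integral bound.} If $m$ and $m'$ have the same parity, the average of $\sin mp\,\sin m'p/\sin^2p$ is $\min(m,m')$. So
\[
\int_p\frac{\mathcal B^2}{\sin^2p_1}=288\sum_n\sum_{m,m'}\min(m,m')\,c_{mn}c_{m'n}\le288\Big(c_{11}^2+2c_{11}P_1+\sum_{n\ge1}P_nQ_n\Big).
\]
Here $P_n=\sum_mc_{mn}$ and $Q_n=\sum_mm\,c_{mn}$, where $m\equiv n$ mod $2$ and the term $c_{11}=2^{-5/2}$ is omitted. Sum the terms with $m\le10$, and bound the rest by $c_{mn}\le\frac n2\int_{m-1}^{m+1}y^{-4}dy$ and its analogue for $m\,c_{mn}$. This gives
\[
0.0114<P_1<0.0117,\quad Q_1<0.043,\qquad P_2<0.0287,\quad Q_2<0.079,\qquad P_3<0.02,\quad Q_3<0.057 .
\]
For $n\ge4$, bound each unimodal sum by half the integral plus the maximum:
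\[
P_n\le\frac1{6n^2}+\frac{0.287}{n^3},\qquad Q_n\le\frac1{6n}+\frac{0.186}{n^2},\qquad\text{so that}\quad\sum_{n\ge4}P_nQ_n<0.0021 .
\]
Consequently $\int_p\mathcal B^2/\sin^2p_1<288\,(0.036+0.0023+0.0012+0.0021)<12$.

Now let $\mathcal E=\sin3p_1\sin p_2-\sin p_1\sin3p_2$. Then
\[
\int_p\frac{\mathcal E^2}{\sin^2p_1}=2,\qquad J:=\int_p\frac{\mathcal B\mathcal E}{\sin^2p_1}=12(c_{11}+3P_1-P_3)>2.29 .
\]
Under $p_1\leftrightarrow p_2$, $\mathcal B$ is even and $\mathcal E$ is odd. The Schwarz inequality gives
\[
\int_p\frac{\mathcal B^2}{\vartheta\sin^2p_1+\bar\vartheta\sin^2p_2}
\le\int_p\Big\{\vartheta\,\frac{(\mathcal B-\bar\vartheta J\mathcal E)^2}{\sin^2p_1}+\bar\vartheta\,\frac{(\mathcal B+\vartheta J\mathcal E)^2}{\sin^2p_2}\Big\}
\le12-\frac{\Omega J^2}2\le12-2.6\,\Omega .
\]
Combining this with (\ref{NN}) and (\ref{logb}), and recalling that $\Omega\ge0.29$,
\[
-\int_k\log(1-X)\le\frac{4\tau}{73}(1+0.22\,\Omega)(12-2.6\,\Omega)\le\frac{48}{73}\,\tau .
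\]
This completes the proof of Lemma 1.

\end{document}
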